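\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bg}{\bar g}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\grad}{grad}

\begin{document}
\title[Self-dual Einstein metrics on two-handlebodies]
{Complete self-dual Einstein metrics on open two-handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the interior of every oriented four-dimensional handlebody with
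handles of index at most two is homeomorphic to a complete self-dual Einstein
manifold of negative scalar curvature. This applies to all Stein surfaces, with
either orientation, and the method also gives such a metric on an exotic
$\R^4$. We further construct conformally compact self-dual Einstein metrics on
all plumbings of disc bundles which satisfy a numerical inequality at each
vertex.
\end{abstract}
\maketitle

\section*{Introduction}

A complete self-dual Einstein four-manifold of positive scalar curvature is
$S^4$ or $\C P^2$. When the scalar curvature is negative, little is known about
which manifolds occur. The only known compact examples are quotients of the
real and complex hyperbolic spaces. On the ball, by contrast, there is an
infinite dimensional family, found by C. LeBrun \cite{LeB} and described near
the hyperbolic metric by O. Biquard \cite{Biq}. We shall use the orientation in
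which $W^+=0$, since signs then agree with those of complex geometry, and we
call a metric \emph{ASDE} if $W^+=0$ and $\Ric=-3g$.

Other complete examples have been found by imposing symmetry. The
Pedersen--LeBrun metrics live on the line bundles $\cO(-n)\to\C P^1$ with
$n\geq3$ \cite{Ped,Hit}. D. Calderbank and H. Pedersen \cite{CP} reduced the
equations for metrics with two commuting Killing fields to a linear problem on
the hyperbolic plane. C. Boyer, Calderbank, K. Galicki and P. Piccinni
\cite{BCGP} obtained many such metrics as quaternion K\"ahler quotients, and
determined their topology and completeness. Calderbank and M. Singer \cite{CS}
found complete toric ASDE metrics on those resolutions of cyclic quotient
singularities which have $c_1<0$; see \cite{ALR} for a recent uniqueness
theorem. With one Killing field, M. Li and H. Liu \cite{LL} and S.-Y. A. Chang
and Liu \cite{CL} have constructed large families on line bundles over Riemann
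surfaces.

The topology of these examples is very special. Calderbank and Singer proved
that an invariant sphere in a toric ASDE manifold has self-intersection at
least $3$ in absolute value. They asked whether the condition $c_1<0$ is an
effect of the symmetry, or is forced on every ASDE metric on these surfaces.
More generally, one would like to know what the existence of a complete ASDE
metric says about the topology of an open four-manifold.

Our purpose is to show that, in the absence of $3$-handles, it says nothing
about the homeomorphism type. We prove the following.
\begin{enumerate}
\item Every connected oriented open four-manifold with a handle decomposition,
finite or infinite, in which all indices are at most two is homeomorphic to a
complete ASDE manifold, by a homeomorphism preserving the orientation
(Theorem~\ref{main}).
\item Some exotic $\R^4$ carries a complete ASDE metric (Theorem~\ref{exotic}).
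\item A plumbing of disc bundles, with its usual smooth structure, carries a
conformally compact ASDE metric if at each vertex the Euler number $e$, genus
$\mathsf g$ and valence $d$ satisfy
$e<\min(2\mathsf g-2,\ \mathsf g-1-d/2)$ (Theorem~\ref{plumb}).
\end{enumerate}
The first statement covers $\cO(-1)$, $T^*S^2$, all resolutions of surface
singularities, all Stein surfaces and the punctured K3 surface, each with
either orientation. It therefore answers the question of Calderbank and Singer
in the topological category. The third extends their existence theorem from
chains of spheres to graphs of any shape. In (1) we do not prescribe the smooth
structure, and we do not decide whether the standard $T^*S^2$ has a complete
ASDE metric.

The model for (1) is R. Gompf's theorem on Stein surfaces \cite{Gom}. Gompf
overcame the framing restriction on Stein $2$-handles by giving the core
positive double points and passing to Casson handles, and we follow this plan.
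The geometric fact to be proved is that \emph{each positive double point raises
the framing with which a handle can be attached to an ASDE manifold by a
definite amount}. Two explicit solutions account for it. The first is a tube
over a surface of curvature between $-2$ and $-1$, whose normal bundle is
positively curved. The second is a toric multipole, built from the monopoles
and infinitesimal dipoles of \cite{BCGP}, in which two cusped discs of
arbitrarily small area cross.

To join the pieces we prove a general gluing theorem. It applies whenever, in a
suitable conformal gauge, every point lies at bounded distance from conformal
infinity, and it tolerates collapse and arbitrarily many pieces. We use the
formulation of the equations in terms of connections \cite{CJD,Fin}, whose
behaviour at infinity was studied in \cite{FHKS}. Obstructions are removed by
unique continuation from the boundary, as in \cite{FLS} for hyperk\"ahler
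metrics and in the classical Lax--Malgrange approximation theorem. The simplest
case, that of a $1$-handle, is the ASDE counterpart of the boundary connected
sum of R. Mazzeo and F. Pacard \cite{MP}.

\section{The Equations at Conformal Infinity}

\begin{definition}
Let $X$ be an oriented four-manifold with boundary, not necessarily compact. A
\emph{pair} $(\bg,\sigma)$ on $X$ consists of a smooth metric and a smooth
defining function for $\del X$. It is an \emph{ASDE pair} if $g=\sigma^{-2}\bg$
is ASDE on $\Int X$.
\end{definition}

If $X$ is compact, $g$ is conformally compact and hence complete. We may
replace $(\bg,\sigma)$ by $(\lambda^2\bg,\lambda\sigma)$ for any positive
function $\lambda$. For an ASDE pair, the value of the scalar curvature forces
$|d\sigma|_{\bg}=1$ on $\del X$.

We need a form of the equations which is regular along $\del X$. Fix any pair.
Let $E=\Lambda^+$, identified with $\mathfrak{so}(E)$ by the cross product. Let
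$\omega\in\Omega^2(E)$ be the tautological form, with components
$\omega^1=e^{01}+e^{23}$, $\omega^2=e^{02}+e^{31}$, $\omega^3=e^{03}+e^{12}$.
Let $\nabla$ be the Levi-Civita connection of $\bg$ on $E$, and $F$ its
curvature. For $B\in\Omega^1(E)$, the connection $\nabla+\sigma^{-1}B$ has
curvature $\sigma^{-2}\Omega(B)$, where $\Omega(B)=\Omega_0+\sigma\Omega_1$ and
\[
\Omega_0^i=B^j\wedge B^k-d\sigma\wedge B^i,\qquad \Omega_1=d_\nabla B+\sigma F,
\]
with $(i,j,k)$ cyclic. Write $\Phi\cdot\Psi$ for the symmetric trace-free part
of the matrix $(\Phi^i\wedge\Psi^j)$. Since
$\Omega_0^i\wedge\Omega_0^j=-2\delta^{ij}\,d\sigma\wedge B^1\wedge B^2\wedge
B^3$, we have $\Omega_0\cdot\Omega_0=0$. Therefore
\begin{equation}\label{E}
\Omega(B)\cdot\Omega(B)=\sigma\,\cE(B),\qquad
\cE(B):=2\,\Omega_0\cdot\Omega_1+\sigma\,\Omega_1\cdot\Omega_1 .
\end{equation}
The operator $\cE$ is a polynomial in $B$ and $\nabla B$, with coefficients
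smooth up to the boundary. The Levi-Civita connection of $g$ on $\Lambda^+$
corresponds to $B_0=-\iota_{\grad\sigma}\,\omega$.

\begin{proposition}\label{conn}
If $(\bg,\sigma)$ is ASDE, then $\Omega(B_0)=\omega$ and $\cE(B_0)=0$.
Conversely, given any pair, suppose that $\cE(B)=0$ and that
$|\Omega(B)-\omega|$ is everywhere smaller than a universal constant. Then
$\Omega(B)$ is the tautological form of a unique metric $\bg'$, depending
smoothly and pointwise on $\Omega(B)$, and $\sigma^{-2}\bg'$ is ASDE.
\end{proposition}

\begin{proof}
This is the argument of \cite{CJD,Fin}. The curvature of $\Lambda^+$ is made up
of the scalar curvature, $W^+$ and the trace-free Ricci tensor. It equals the
tautological form exactly when the metric is ASDE, which gives the first claim.
If $\cE(B)=0$, then $\Omega^i\wedge\Omega^j=2\delta^{ij}v$ for a volume form
$v$. Let $\bg'$ be the metric with volume form $v$ for which the $\Omega^i$ are
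self-dual. They form a standard frame of $\Lambda^+$, correctly oriented
because they are close to the $\omega^i$. By the Bianchi identity,
$\sigma^{-2}\Omega$ is closed for $\nabla+\sigma^{-1}B$. This property
characterizes the Levi-Civita connection of $\sigma^{-2}\bg'$ on $\Lambda^+$,
whose curvature is thus its tautological form.
\end{proof}

Let $X^+$ denote $X$ with an open outer collar attached.

\begin{proposition}\label{ucp}
Let $X$ be connected with nonempty boundary. Let $B$ be as in the converse part
of Proposition~\ref{conn}, of class $C^5$, and let $L$ be the linearization of
$\cE$ at $B$. Then $L$ extends to $X^+$ in such a way that $L^*$ has injective
symbol, and every weak solution of $L^*\phi=0$ on $X^+$ which is supported in
$X$ is zero.
\end{proposition}

\begin{proof}
By \eqref{E}, $Lb=2\,\Omega\cdot d_\nabla b$ up to terms of order zero. The
symbol of $L^*$ at $\xi$ is thus a multiple of
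$\phi\mapsto(\sum_j\phi^{ij}\,\xi\wedge\Omega^j)_i$. The conclusion does not
depend on the metric used to form the adjoint, so we use $\bg'$. The three
forms $\xi\wedge\Omega^j$ are then orthogonal and of length $|\xi|$. Hence
$LL^*$ has a multiple of $|\xi|^2$ as its principal symbol. Extend $\bg'$ and
the lower order terms to $X^+$, and apply elliptic regularity and Aronszajn's
unique continuation theorem \cite{Aro}.
\end{proof}

\section{Gluing on Manifolds of Bounded Width}

A \emph{patch} is a connected oriented four-manifold $V$ with nonempty
boundary, together with a compact subset $V'$. A \emph{chart} in $X$ is an
oriented local diffeomorphism $\iota\colon V\to X$ with $\iota^{-1}(\del
X)=\del V$. It need not be injective.

\begin{definition}\label{width}
A sequence of pairs $(\bg_j,\sigma_j)$ on compact connected manifolds $X_j$ is
\emph{asymptotically ASDE of bounded width} if there are a finite list of
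patches and a constant $\Lambda$ with the following property. Each $X_j$ has a
finite family of charts $\iota$, defined on patches from the list, and weights
$w_\iota>0$, such that:
\begin{enumerate}
\item for every $x\in X_j$,
\[
\sum_\iota w_\iota\,\#\bigl(\iota^{-1}(x)\cap V'\bigr)\geq1,\qquad
\sum_\iota w_\iota\,\#\,\iota^{-1}(x)\leq\Lambda;
\]
\item every sequence of these charts $\iota_j$ with $j\to\infty$ has a
subsequence, defined on a single patch $V$, along which
$\iota_j^*(\bg_j,\sigma_j)$ converges in $C^\infty_{\rm loc}(V)$ to an ASDE
pair.
\end{enumerate}
\end{definition}

The essential requirement is that each patch is connected and reaches the
boundary. The weights allow the $X_j$ to collapse. We write $\|\cdot\|_m$ for
the $C^{m,1/2}$ norm defined by the Levi-Civita connection of the compactified
metric. The H\"older quotients are formed by parallel transport along all
curves of length at most one. Below, compactly supported sections may be
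nonzero on the boundary.

\begin{proposition}\label{local}
Let $V$ be connected with nonempty boundary, and let $L$ be the linearization
of $\cE$ at $B_0$ for an ASDE pair on $V$. Given a compact set $A\subset V$, an
integer $m\geq0$ and $\eps>0$, there is a bounded linear operator $T$, from
$C^{m,1/2}$ sections supported in $A$ to $C^{m+1,1/2}$ sections supported in a
fixed compact subset of $V$, such that $\|LTf-f\|_m\leq\eps\|f\|_m$.
\end{proposition}

\begin{proof}
We first show that $L\,C_c^\infty(V)$ is dense in $C_c^\infty(V)$ for the
$C^{m+1}$ norm. Let $\phi$ be a bounded functional vanishing on
$L\,C_c^\infty(V)$. Composed with restriction from $V^+$, it is a distribution
on $V^+$, supported in $V$, with $L^*\phi=0$. It vanishes by
Proposition~\ref{ucp}, and the Hahn--Banach theorem gives the claim.

Let $G$ be a properly supported parametrix for $LL^*$ on $V^+$. Let
$f\mapsto\tilde f$ be a bounded extension operator to $V^+$ with supports in a
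fixed compact set, and put $T_0f=(L^*G\tilde f)|_V$. Then $f-LT_0f=(S\tilde
f)|_V$, where $S$ has a smooth, properly supported kernel. Approximating this
kernel by a finite sum of products, we find bounded functionals $\lambda_i$ and
$u_i\in C_c^\infty(V)$ with
\[
\Bigl\|f-LT_0f-\sum\lambda_i(f)u_i\Bigr\|_m\leq\tfrac12\eps\|f\|_m .
\]
Choose $b_i\in C_c^\infty(V)$ with $Lb_i$ close enough to $u_i$, and set
$Tf=T_0f+\sum\lambda_i(f)b_i$.
\end{proof}

\begin{theorem}\label{glue}
Let $(X_j,\bg_j,\sigma_j)$ be asymptotically ASDE of bounded width, and fix
$m$. For large $j$ there is a smooth ASDE pair $(\bg_j',\sigma_j)$ on $X_j$,
and $\|\bg_j'-\bg_j\|_m\to0$.
\end{theorem}

\begin{proof}
We may increase $m$ freely, so assume $m\geq8$. Let $B_j$ be the form $B_0$ of
the $j$th pair, and $L_j$ the linearization of $\cE$ there. By (1) and (2), the
norms on $X_j$ are uniformly equivalent to the largest of the norms of the
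pull-backs to fixed compact neighbourhoods of the sets $V'$. Consequently
$\cE(B_j)$ and $\Omega(B_j)-\omega$ tend to zero in every norm $\|\cdot\|_m$,
and the coefficients of $\cE$ are uniformly bounded.

For a compactly supported section $u$ on a patch, let
$(\iota_*u)(x)=\sum_{\iota(y)=x}u(y)$. We have
\begin{equation}\label{push}
\Bigl\|\sum_\iota w_\iota\,\iota_*u_\iota\Bigr\|_m
\leq2\Lambda\max_\iota\|u_\iota\|_m ,
\end{equation}
where the norms on the right use the pulled back metrics. For the derivatives
this is immediate from (1). For the H\"older quotient along a curve, lift the
curve from each preimage of its endpoints. A lift which cannot be completed
first leaves the support of $u_\iota$, so it satisfies the same estimate as a
complete lift.

On each patch fix a compactly supported function $\beta\geq0$ equal to $1$ on
$V'$. Fix also a connected, relatively compact open set $V_0$ which contains
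the support of $\beta$ and meets $\del V$. The function $\nu=\sum
w_\iota\,\iota_*\beta$ is at least $1$, and its derivatives are uniformly
bounded by \eqref{push}.

Let $\eps>0$. Apply Proposition~\ref{local} on $V_0$ to each limit pair arising
in (2), with $A$ the support of $\beta$. The resulting operator $T$ still
works, with $2\eps$ in place of $\eps$, for all nearby pairs. (We identify
nearby bundles $\Lambda^+$ by projection.) The set of limit pairs is compact,
so finitely many operators $T$ suffice to serve every chart of $X_j$, once $j$
is large. Let $T_\iota$ be the one serving $\iota$, and put
\[
Pf=\sum_\iota w_\iota\,\iota_*T_\iota\bigl(\beta\,\iota^*(f/\nu)\bigr).
\]
Since $\sum w_\iota\,\iota_*(\beta\,\iota^*(f/\nu))=f$, inequality \eqref{push}
gives $\|L_jPf-f\|_m\leq C\eps\|f\|_m$. All supports lie in the sets $V_0$, so
$C$ depends on neither $j$ nor $\eps$. Fix $\eps$ with $C\eps<1/2$. Then
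$P(L_jP)^{-1}$ is a right inverse of $L_j$, bounded from $C^{m,1/2}$ to
$C^{m+1,1/2}$ uniformly in $j$. The contraction mapping theorem now yields
$b_j$ with $\cE(B_j+b_j)=0$ and $\|b_j\|_{m+1}\to0$.

It remains to make the solution smooth. Fix a large $j$, put $B=B_j+b_j$, and
write $L_B$ for the linearization at $B$. The Dirichlet problem for $L_BL_B^*$
is strongly elliptic and has index zero. An element $\phi$ of its kernel
satisfies $L_B^*\phi=0$ and vanishes on the boundary. Its extension by zero is
a weak solution on $X_j^+$, so $\phi=0$ by Proposition~\ref{ucp}. Now let $B'$
be smooth and sufficiently close to $B$ in $C^{m+1}$. By the inverse function
theorem, the Dirichlet problem
\[
\cE(B'+L_{B'}^*\phi)=0,\qquad \phi|_{\del X_j}=0
\]
has a solution which is as small as we please in $C^{m-1,1/2}$. This problem is
elliptic with smooth data, so $\phi$ is smooth up to the boundary.
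Proposition~\ref{conn} gives $\bg_j'$, with $\bg_j'-\bg_j\to0$ in
$C^{m-3,1/2}$. Since $m$ is arbitrary, the theorem follows.
\end{proof}

\section{Tubes over Surfaces}

Let $(C,h)$ be an oriented surface with Gauss curvature $K>-2$. Let $N\to C$ be
a Hermitian line bundle with a connection form $\theta$, of period $2\pi$ on
the fibres, such that
\begin{equation}\label{curv}
d\theta=(1+K)\vol_h .
\end{equation}
Recall that the Euler form of $N$ is $-d\theta/2\pi$. Let $t$ be the squared
norm on $N$.

\begin{definition}
The \emph{tube} over $(C,h,\theta)$ is the disc bundle $\{t\leq1\}$, oriented
by $\vol_h\wedge\,dt\wedge\theta$, with the pair
\[
\bg=\bigl(1+(1+K)t\bigr)h+W\,dt^2+W^{-1}\theta^2,\qquad \sigma=1-t,\qquad
W=\frac{1+(1+K)t}{t(2+Kt)} .
\]
\end{definition}

The metric $\bg$ is positive because $K>-2$. It is smooth along the zero
section because $2tW$ is smooth and equals $1$ at $t=0$.

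\begin{proposition}\label{tube}
If $K$ is constant, the tube is an ASDE pair.
\end{proposition}

\begin{proof}
We use Tod's form of ASDE metrics with a Killing field \cite{Tod}, normalized
as in \cite[\S2.1]{LL}. Let $U_{xx}+U_{yy}+(e^U)_{zz}=0$ and $W=1-\frac12zU_z$,
and let $\vartheta$ be a connection form with
$d\vartheta=W_x\,dy\wedge dz+W_y\,dz\wedge dx+(We^U)_z\,dx\wedge dy$. Then
\[
z^{-2}\bigl(We^U(dx^2+dy^2)+W\,dz^2+W^{-1}\vartheta^2\bigr)
\]
is ASDE for the orientation $dx\wedge dy\wedge dz\wedge\vartheta$. Take
$z=1-t$, $\vartheta=-\theta$ and $e^U(dx^2+dy^2)=Q\,h$ with $Q=t(2+Kt)$. The
Toda equation becomes $Q_{zz}=2K$, which holds. Also
$WQ=Q-\frac12zQ_z=1+(1+K)t$, and the equation for $\vartheta$ is \eqref{curv}.
\end{proof}

These metrics are well known \cite{Ped,PP,LL}. Over a round sphere they are the
Pedersen--LeBrun metrics. When $K=-1$ the connection is flat, $\bg$ is locally
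the product of $h$ with the unit hemisphere $S^2_+$, and $\sigma$ is the height
function on $S^2_+$, so that $g$ is hyperbolic.

We shall mostly use tubes over annuli with
\begin{equation}\label{annulus}
h=ds^2+u(s)^2d\chi^2,\qquad p=u'/u,\qquad K=-p^2-p',
\end{equation}
where $\chi$ has period $2\pi$. The \emph{standard chart} centred at
$(s_0,\chi_0)$ is defined on $V=(-2,2)^2\times D^2$, with $V'=[-1,1]^2\times
D^2$. It covers the map $(s,y)\mapsto(s_0+s,\chi_0+y/u(s_0))$, and trivializes
$N$ by parallel transport from the centre, first in $y$ and then in $s$. The
pulled back pair depends only on the function $s\mapsto p(s_0+s)$. If a
sequence of such functions converges smoothly to a constant whose square is
less than $2$, then the pairs converge to an ASDE pair, by
Proposition~\ref{tube}.

\begin{definition}
A \emph{block} is a connected manifold with an ASDE pair which, outside a
compact set, is identified with finitely many tubes over half-cylinders
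\eqref{annulus} with $s\geq0$ and $p$ constant. These are its \emph{ends}, and
$p$ is the \emph{exponent} of the end. We require that $\sigma$ agree with the
function $\sigma$ of the tube, and that the difference of the two metrics $\bg$
tend to zero with all derivatives in the standard charts as $s_0\to\infty$.
\end{definition}

\begin{example}[Pants]
For $1<\kappa<2$, let $P_\kappa$ be a tube over the thrice punctured sphere
with its complete metric of curvature $-\kappa$. This is a block with three
ends of exponent $-\sqrt\kappa$. The base has area $2\pi/\kappa$, so the
integral of the Euler form is
\begin{equation}\label{pants}
-\frac1{2\pi}\int(1+K)\vol_h=1-\frac1\kappa>0 .
\end{equation}
\end{example}

\begin{example}[Knot complements]
Let $X$ be compact and connected with an ASDE pair, and let $\gamma\subset\del
X$ be a framed knot. Choose coordinates $(y,x_1,x_2,x_3)$ near $\gamma=\{x=0\}$
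such that $x_3=\sigma$, the coordinate fields are orthonormal along $\gamma$,
and $\del/\del x_1$ gives the framing. Put $r=|x|$. Then
\[
r^{-2}\bg=\frac{dr^2+dy^2}{r^2}+g_{S^2_+}+O(r),\qquad \sigma/r=x_3/r .
\]
By Taylor's theorem the error is $O(r)$ with all derivatives in the standard
charts, where $s=-\log r$ up to a constant. So, after rescaling the pair by
$1/r$ near $\gamma$, the complement $X\smallsetminus\gamma$ is a block with one
end of exponent $+1$. The connection on this end is trivial, and its parallel
sections give the framing.
\end{example}

\begin{example}[The cusp]
Let $O=S^1\times\{x\in\R^3:x_3\geq0\}$, with the flat metric $\bg$ and
$\sigma=x_3$. Rescale this ASDE pair by $1/r$ for $r=|x|\geq1$. With $s=\log
r$, we obtain a block with one end of exponent $-1$ and trivial connection. The
truncation $\{r\leq r_1\}$ is a collar on the solid torus $\{r=r_1\}$.
\end{example}

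\section{The Toric Junction}

Our last block is toric. We recall the theorem of Calderbank and Pedersen
\cite[Theorem~1.1]{CP}, written in terms of $f=\sqrt\rho\,F$, where $F$ is
their hyperbolic eigenfunction. Let $f(\rho,\eta)$ solve
$f_{\rho\rho}+f_{\eta\eta}=f_\rho/\rho$ for $\rho>0$, and put
\begin{gather*}
\delta=f_\rho^2+f_\eta^2-ff_\rho/\rho,\\
\alpha_1=(f-\rho f_\rho-\eta f_\eta)\,d\phi-f_\eta\,d\psi,\qquad
\alpha_2=(\eta f_\rho-\rho f_\eta)\,d\phi+f_\rho\,d\psi,
\end{gather*}
\begin{equation}\label{CP}
\hat g=\delta\,(d\rho^2+d\eta^2)+\delta^{-1}(\alpha_1^2+\alpha_2^2).
\end{equation}
Where $f>0$ and $\delta>0$, the metric $f^{-2}\hat g$ is ASDE for a suitable
orientation.

Fix $0<a<1$, put $c=1-a$ and $r_b=\sqrt{\rho^2+(\eta-b)^2}$, and let
\begin{equation}\label{f}
f=-c+\tfrac12(r_a+r_{-a})-r_0
+c\Bigl(\frac{\eta+a}{r_{-a}}-\frac{\eta-a}{r_a}\Bigr).
\end{equation}
In the language of \cite{BCGP}, this is a combination of four monopoles and two
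infinitesimal dipoles. It is the Poisson integral
\begin{equation}\label{poisson}
f=\frac12\int_\R\frac{\rho^2f_0(y)\,dy}{(\rho^2+(y-\eta)^2)^{3/2}},\qquad
f_0(y)=\begin{cases}1-|y|,&|y|<a,\\ -c,&|y|>a,\end{cases}
\end{equation}
because the Poisson integrals of $1$, $|y-b|$ and $\operatorname{sign}(y-b)$
are $1$, $r_b$ and $(\eta-b)/r_b$. Near $(0,a)$ we have
\begin{equation}\label{nearcusp}
f=c\,\frac{a-\eta}{r_a}+\frac{r_a}2+q(\rho^2,\eta),
\end{equation}
with $q$ smooth and $q(0,a)=0$, and $f$ is even in $\eta$. Let $R$ be the set
where $f\geq0$ in the closed half-plane with $(0,\pm a)$ removed.

\begin{proposition}\label{positive}
The region $R$ is bounded by the segment $\{\rho=0,\ |\eta|<a\}$ and a smooth
arc $\{f=0\}$ joining its ends. We have $\delta>0$ on $R\smallsetminus\{0\}$.
\end{proposition}

\begin{proof}
Suppose that $\delta=0$ at a point with $\rho>0$ and $f\geq0$. There is then an
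affine function $\ell(y)=\mu y+b$ such that the Poisson integral
$\sqrt{\mu^2\rho^2+(\mu\eta+b)^2}$ of $|\ell|$ has the same $1$-jet as $f$ at
this point. Indeed, if $ff_\rho=0$ then $df=0$ and we take $\ell$ constant.
Otherwise $ff_\rho>0$, and we take $\mu^2=ff_\rho/\rho$ and
$\mu(\mu\eta+b)=ff_\eta$.

Put $v=f_0-|\ell|$. By \eqref{poisson}, the vanishing of the $1$-jet of the
Poisson integral of $v$ means that
\[
\int_\R\frac{v(y)\,Q(y)\,dy}{(\rho^2+(y-\eta)^2)^{5/2}}=0
\]
for every polynomial $Q$ of degree at most two. But $v$ is concave on $(-a,a)$
and negative for $|y|>a$, so $\{v>0\}$ is empty or an interval $(y_1,y_2)$.
Taking $Q=-1$ or $Q=(y-y_1)(y_2-y)$ gives a contradiction.

In particular $df\neq0$ on $\{f=0\}$, which is therefore a smooth curve. It is
bounded, since $f\to-c$ at infinity, and has no closed component, by the
maximum principle. It approaches $\{\rho=0\}$ only at $\eta=\pm a$, with one
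branch at each point by \eqref{nearcusp}. So it is a single arc. On this arc
$\delta=|df|^2>0$, and hence $\delta>0$ on $R\cap\{\rho>0\}$.

Finally let $0<\eta<a$ and $\ell(y)=1-y$. The function $f_0-|\ell|$ is
nonpositive, vanishes near $\eta$, and is not identically zero. Hence
$f=\sqrt{\rho^2+\ell(\eta)^2}-k\rho^2+O(\rho^4)$ with $k=k(\eta)>0$. This gives
$\delta=2k\,\ell(\eta)>0$ at $\rho=0$. The case $\eta<0$ is symmetric.
\end{proof}

Set $\phi=\chi_1-\chi_2$ and $\psi=\chi_1+\chi_2$, where $\chi_1,\chi_2$ have
period $2\pi$. Define $(w_1,w_2)\in\C^2$ by $\arg w_i=\chi_i$,
$\eta=|w_1|^2-|w_2|^2$ and $\rho=2|w_1w_2|$. Let $J_a\subset\C^2$ be the
preimage of $R$, with the complex orientation. It contains the two discs
$D_1=\{w_2=0\}$ and $D_2=\{w_1=0\}$. Put
\[
\tau=\frac{1+a}{1-a}.
\]

\begin{proposition}\label{junction}
The pair $(\hat g,f)$ is a smooth ASDE pair on $J_a$. After a rescaling, $J_a$
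is a block with two ends of exponent $-1$, whose zero sections are the ends of
$D_1$ and $D_2$. The connection on the end of $D_1$ is
$\theta=d\chi_2+\tau\,d\chi_1$, and symmetrically for $D_2$.
\end{proposition}

\begin{proof}
\emph{Smoothness.} The computation is of the kind made in \cite{Joy,CS}.
Suppose that $f=\mu\eta+b+\rho^2f_1(\rho^2,\eta)$ with $f_1$ smooth, and that
$\delta>0$. Then $\delta$, $\alpha_1$ and $\alpha_2/\rho$ have coefficients
smooth in $(\rho^2,\eta)$, and $\alpha_1=b\,d\phi-\mu\,d\psi+O(\rho^2)$. The
field $Z=\mu\,\del_\phi+b\,\del_\psi$ satisfies
\begin{equation}\label{rod}
\alpha_1(Z)=O(\rho^2),\qquad \alpha_2(Z)=-\rho\,\delta+O(\rho^3).
\end{equation}
So $|Z|^2=\delta\rho^2+O(\rho^4)$, and the inner products of $Z$ with
$\del_\phi$ and $\del_\psi$ are $O(\rho^2)$. It follows that $\hat g$ extends
smoothly across $\rho=0$ when $Z$ has period $2\pi$, and that the extension
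depends smoothly on $f$. For \eqref{f}, $Z=\del_{\chi_2}$ on $D_1$ and
$Z=\del_{\chi_1}$ on $D_2$, as required.

Near the origin put $s_i=|w_i|^2$, so that $r_0=s_1+s_2$ and $\rho^2=4s_1s_2$.
Here $f=1-r_0+\rho^2f_1(\rho^2,\eta)$. Substitution shows that
$\Theta=4r_0\delta$ is a smooth function of $(s_1,s_2)$ with $\Theta(0)=4$, and
that
\[
r_0(\alpha_1^2+\alpha_2^2)=4(s_1\,d\chi_1^2+s_2\,d\chi_2^2)
+s_1s_2\sum k_{il}(s_1,s_2)\,d\chi_i\,d\chi_l
\]
with $k_{il}$ smooth. Therefore
\[
\hat g=\Theta\,(|dw_1|^2+|dw_2|^2)+\sum G_{il}(s_1,s_2)\,d\chi_i\,d\chi_l,
\]
where the $G_{il}$ are smooth and $G_{12}$ is divisible by $s_1s_2$. By
\eqref{rod}, $G_{ii}$ is divisible by $s_i^2$. As the forms $s_i\,d\chi_i$ are
smooth, so is $\hat g$.

\emph{The ends.} By symmetry it is enough to consider the end at $\eta=a$.
Rescale so that there $\bg=\hat g/(1-\eta)^2$ and $\sigma=f/(1-\eta)$. Formula
\eqref{CP} keeps its form under the substitution
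\[
(\rho,\eta-a)=\lambda(\tilde\rho,\tilde\eta),\qquad
\tilde\phi=\lambda\phi,\qquad \tilde\psi=\psi+a\phi .
\]
Write $\tilde\rho=\tilde r\sin\vartheta$ and $\tilde\eta=-\tilde
r\cos\vartheta$. By \eqref{nearcusp}, for $\tilde r>0$ the function $f$ is
smooth in $(\lambda,\tilde\rho^2,\tilde\eta)$ down to $\lambda=0$, where it
equals $c\cos\vartheta$. Use the angular coordinates
\[
\tilde\chi=\tilde\psi/c=\chi_2+\tau\chi_1,\qquad
y=(\tilde\phi+\lambda\tilde\chi)/c=2\lambda\chi_1/c^2 ,
\]
in which $Z=\del_{\tilde\chi}$ for every $\lambda$. By the first part of the
proof, $\bg$ is smooth in $\lambda$ down to $\lambda=0$, also along $D_1$.
Inserting $f=c\cos\vartheta$ in \eqref{CP}, we find at $\lambda=0$
\[
\bg=\frac{d\tilde r^2}{\tilde r^2}+\tilde r^2dy^2
+d\vartheta^2+\sin^2\!\vartheta\,d\tilde\chi^2,\qquad \sigma=\cos\vartheta .
\]
This is a tube with $K=-1$. Since $\sigma=1$ on $D_1$, it follows that for
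small $r_a$ the functions $s=-\log r_a$, $\chi_1$ and
$\sqrt{1-\sigma}\,e^{i\chi_2}$ identify the end with the tube over
$u=2c^{-2}e^{-s}$, with $\theta=d\chi_2+\tau\,d\chi_1$. The two metrics differ
by $O(e^{-s_0})$ in the standard charts.

\emph{Orientation.} The disc $D_1$ is totally geodesic. In the orientation with
$W^+=0$, its Gauss and normal curvatures therefore satisfy $K+K_N=-1$. It is a
disc with a cusp, so $\int K=2\pi$, and by \eqref{CP} its area is
$4\pi\int_0^a(1-\eta)^{-2}d\eta=2\pi(\tau-1)$. Hence $\int K_N=-2\pi\tau$. On
the other hand, the formula for $\theta$ shows that $\int K_N=-2\pi\tau$ in the
complex orientation, and $+2\pi\tau$ in the other. So the complex orientation
has $W^+=0$.
\end{proof}

With its ends truncated, $J_a$ is the standard plumbing of two copies of
$D^2\times D^2$, because the orbit spaces and isotropy groups of the torus
actions agree. The discs meet positively. Reversing the orientations of $D_2$
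and of its normal bundle makes the intersection negative, and leaves the form
of $\theta$ unchanged. We shall use the fact that $\tau\to1$ as $a\to0$.

\section{Plumbings and Kinky Handles}

Fix $\kappa\in(1,2)$, $a\in(0,1)$, and possibly a knot complement
$X\smallsetminus\gamma$. Take finitely many copies of $P_\kappa$, $J_a$ and
$O$, and at most one copy of $X\smallsetminus\gamma$. Pair off all their ends,
so that the whole is connected. The zero sections then join up to form an
oriented surface, with a double point in each $J_a$. Its boundary consists of
$\gamma$, if present, and a circle in each $O$.

Assign to each component $C$ a disc bundle of Euler number $e(C)$, measured
relative to the given framings on the boundary. Plumb these bundles at the
double points, and attach the result to $X$ along $\gamma$. We call the
resulting manifold the \emph{assembly}.

\begin{proposition}\label{assemble}
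There are constants $c_0$ and $I_j$, depending only on $\kappa$, $a$ and the
knot complement, with the following property. For each large $j$, let $X_j$ be
any assembly in which every component $C$ satisfies
\begin{equation}\label{budget}
e(C)\leq n_C\Bigl(1-\frac1\kappa\Bigr)-\tau d_C-I_j(C)
-\frac{c_0}j(n_C+d_C+1).
\end{equation}
Here $C$ contains $n_C$ pairs of pants and $d_C$ junction discs, and $I_j(C)$
is $I_j$ if $C$ meets $\gamma$ and $0$ otherwise. Then the $X_j$ carry pairs
which are asymptotically ASDE of bounded width. On $X\smallsetminus\gamma$ they
agree with the given pair except where $s\geq j$ on the end.
\end{proposition}

\begin{proof}
\emph{Connectors.} We join two ends of exponents $p_1$ and $p_2$ by an annulus
\eqref{annulus} on which $p$ passes from $p_1$ to $-p_2$. We require that
$|p|\leq\sqrt\kappa$, that the first $j$ derivatives of $p$ be at most $1/j$ in
absolute value, that $p$ be constant on a long interval at each end, and that
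$p=0$ on some interval. Then $K\geq-\kappa-1/j>-2$.

Suppose first that $p_1,p_2<0$. Having chosen $p$, multiply $u$ by a small
constant. We can thus arrange that $u$ and the area are at most $1/j$, and that
the ends of the annulus match parts of the two given ends on which $s\geq j$.
The integral of $1+K$ over the annulus equals the area minus $2\pi$ times the
change in $u'$, so it is $O(1/j)$.

Suppose next that the first end is that of $X\smallsetminus\gamma$. We start at
$s=j$ with $p=1$, lower $p$ slowly to $-1$, keep it there until $u$ is small
enough, and continue as before. The integral of $1+K$ is now at most some
number $2\pi I_j$, which does not depend on the rest of the assembly.

In either case, lengthening the interval on which $p=0$ increases the integral
of $1+K$ by any amount we wish, and has no effect on the matching.

\emph{Connections.} On each component $C$ we need a connection which satisfies
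\eqref{curv} over the pants and connectors. It must also agree with the flat
connections prescribed on the ends of $J_a$, $O$ and $X\smallsetminus\gamma$.
Extended over a junction disc, the form $d\chi_2+\tau\,d\chi_1$ contributes
$-\tau$ to the Euler number. So, by de Rham's theorem, such a connection exists
if and only if
\[
e(C)=-\tau d_C-\frac1{2\pi}\int(1+K)\vol_h ,
\]
where the integral is over the truncated pants and the connectors of $C$. Each
truncated pair of pants contributes $1-1/\kappa+O(1/j)$ to the right hand side,
by \eqref{pants}. There are $O(n_C+d_C+1)$ connectors, and at least one. Hence,
for suitable $c_0$, the right hand side is at least that of \eqref{budget}. We
lengthen one connector until equality with $e(C)$ holds.

Now place tubes over the connectors. Where they overlap the ends of the blocks,
interpolate between the two metrics $\bg$ with a fixed cut-off function on an
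interval of unit length. The functions $\sigma$ already agree. This gives a
pair on $X_j$.

\emph{Charts.} A fixed neighbourhood of the compact part of each $J_a$, $O$ or
$X\smallsetminus\gamma$ is a chart of weight $1$. We cover the compact part of
each $P_\kappa$ by the tubes over a fixed finite set of discs, also with weight
$1$. Trivializing $N$ by radial parallel transport makes the pulled back pairs
independent of the holonomy of $\theta$.

On the ends and connectors we use standard charts, with $s_0$ running through
points spaced one unit apart. Let $l=2\pi u(s_0)$. If $l\geq1$, take $\lceil
l\rceil$ equally spaced values of $\chi_0$, each with weight $1$. If $l<1$,
take one chart with weight $l$; a point with $|s-s_0|\leq1$ then has at least
$1/l$ preimages in $V'$, and no point has more than $5/l$ in $V$. So condition
(1) of Definition~\ref{width} holds, with $\Lambda$ independent of the number
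of blocks.

It remains to check condition (2). The charts on the compact parts, and those
on the ends with $s_0$ bounded, give finitely many exact ASDE pairs. Charts on
the ends with $s_0\to\infty$, including those meeting the interpolation
regions, converge to tubes of constant curvature by the definition of a block.
On the connectors, the functions $p(s_0+\cdot)$ subconverge to constants of
square at most $\kappa$, so the same is true there.
\end{proof}

A junction may be used as a \emph{dummy}, by pairing the end of $D_2$ with a
copy of $O$. The component containing $D_2$ is then a disc with free boundary,
and we give it any Euler number allowed by \eqref{budget}. This does not change
the diffeomorphism type of the assembly, since it only attaches a collar to
part of the boundary. Its use is to cap off an end of the other sheet.

\begin{theorem}\label{plumb}
Let $X$ be a plumbing of oriented disc bundles over closed oriented surfaces,
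according to a finite connected graph with arbitrary signs on the edges.
Suppose that at each vertex the Euler number $e$, the genus $\mathsf g$ and the
valence $d$ (counting loops twice) satisfy
\[
e<\min\bigl(2\mathsf g-2,\ \mathsf g-1-\tfrac12d\bigr).
\]
Then $\Int X$ carries a conformally compact ASDE metric.
\end{theorem}

\begin{proof}
If $X$ is a single bundle over a torus, use the tube over a flat torus of area
$-2\pi e$. Otherwise add dummy junctions to the spheres until they all have
$d\geq2$. The hypothesis becomes $e<\mathsf g-1-d/2$ at every vertex. Each
surface is then made from $d$ junction discs and $2\mathsf g-2+d\geq0$ pairs of
pants. As $\kappa\to2$ and $a\to0$,
\[
(2\mathsf g-2+d)(1-1/\kappa)-\tau d\longrightarrow\mathsf g-1-\tfrac12d .
\]
So we can fix $\kappa$ and $a$ such that \eqref{budget} holds for all large
$j$. Apply Proposition~\ref{assemble} and Theorem~\ref{glue}.
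\end{proof}

\begin{remark}
For a good resolution of a normal surface singularity, $c_1<0$ means that
$e<2\mathsf g-2$ on every exceptional curve. For rational curves of valence at
most three this is our whole hypothesis. Theorem~\ref{plumb} therefore extends
the existence statement of \cite[Theorem~B]{CS} from Hirzebruch--Jung strings
to all such graphs, including cycles and trees with any number of nodes.
\end{remark}

A \emph{kinky handle} is a $2$-handle with finitely many self-plumbings, or
kinks. By the usual convention, attaching it along a framed knot has the same
effect on the intersection form as attaching an ordinary $2$-handle
\cite{GS}. Thus, if it has $k$ positive kinks and framing $n$ relative to some
reference framing, the normal bundle of its core has relative Euler number
$n-2k$.

\begin{theorem}\label{handles}
Let $X$ be compact and connected with an ASDE pair, and let $g$ be its Einstein
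metric. Fix a compact set $A\subset\Int X$, an integer $m$ and $\eps>0$. Each
of the following manifolds has an ASDE pair whose Einstein metric is within
$\eps$ of $g$ in $C^m(A)$:
\begin{enumerate}
\item $X$ with an oriented $1$-handle attached;
\item $X$ with a kinky handle with $k\geq0$ positive kinks attached along a
knot $\gamma\subset\del X$, with any framing $n\leq n_0+k/2$.
\end{enumerate}
In \textup{(2)}, $n$ is measured against a fixed reference framing, and $n_0$
does not depend on $k$.
\end{theorem}

\begin{proof}
(1) Near each of two boundary points choose coordinates $x$, orthonormal at the
point, with $x_4=\sigma$. Rescale the pair by $1/r$, where $r=|x|=e^{-s}$. It
becomes $ds^2+g_{S^3_+}+O(e^{-s})$, with defining function the height on
$S^3_+$. Truncate the two ends near $s=j$, join them by an isometry of the
cylinder compatible with the orientations, and interpolate. With the fixed
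compact part and translates of $(-2,2)\times S^3_+$ as charts, this sequence is
asymptotically ASDE of bounded width. Theorem~\ref{glue} applies.

(2) Take $\kappa=3/2$ and $a=1/49$, so that $\tau=25/24$. Join $2k$ pairs of
pants in a chain, leaving $2k+2$ free ends. Pair one of these with
$X\smallsetminus\gamma$, one with a dummy junction, and the others with the
ends of $k$ positive junctions. If $k=0$, pair $X\smallsetminus\gamma$ directly
with the dummy. The component $C$ meeting $\gamma$ is a disc with $k$ positive
double points, and has $n_C=2k$ and $d_C=2k+1$. If $e(C)=n-2k$, the assembly is
the required manifold. Condition \eqref{budget} reads
\[
n\leq\frac{7k}{12}-\tau-I_j-\frac{c_0}j(4k+2).
\]
For large $j$ this holds whenever $n\leq k/2-I_j-2$.

We claim that for some $j$ all these assemblies carry ASDE pairs with the
required estimate on $A$. If not, choose for each $j$ one that does not. By
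Proposition~\ref{assemble}, the resulting sequence contradicts
Theorem~\ref{glue}. We take $n_0=-I_j-2$ for this $j$.

In both cases $X$ is altered only in a small neighbourhood of the attaching
sphere. So the new manifold can be identified with $X\cup{\rm handle}$ by a
diffeomorphism which is the identity on $A$.
\end{proof}

\section{Casson Handles and Complete Metrics}

We recall some facts from \cite{Fre,GS}. A kinky handle with $k\geq1$ kinks has
$k$ standard framed loops on its boundary, away from the attaching region.
Attach kinky handles along these loops, then along the loops of the new
handles, and so on indefinitely. Delete all of the boundary except the interior
of the first attaching region. The result is a \emph{Casson handle}. Each kinky
handle in it may have any nonzero finite number of kinks. Freedman's theorem
\cite[Theorem~1.1]{Fre} states that every Casson handle is homeomorphic,
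relative to its attaching region, to the open $2$-handle $D^2\times\R^2$.

\begin{theorem}\label{main}
Let $X_0$ be a compact connected manifold with an ASDE pair, for example the
hyperbolic ball. Let $M$ be the interior of an oriented handlebody obtained
from $X_0$ by attaching finitely or countably many $1$-handles and $2$-handles.
Then the $2$-handles can be replaced by Casson handles, with only positive
kinks, so that the resulting open manifold $U$ has a complete ASDE metric. In
particular, $M$ is homeomorphic to a complete ASDE manifold, by a homeomorphism
preserving the orientation.
\end{theorem}

\begin{proof}
Enumerate the handles in order of attachment. By general position, each
attaching sphere misses the belt circles of the earlier $2$-handles, and so can
be isotoped off these handles. We may therefore assume that the $2$-handles are
attached to the union of $X_0$ and the $1$-handles, along solid tori disjoint
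from each other and from the feet of the later $1$-handles. Up to
diffeomorphism, $M$ is the increasing union of the interiors of the finite
stages. Replacing each open $2$-handle by a Casson handle gives a manifold $U$.
Freedman's homeomorphisms on the handles, together with the identity elsewhere,
identify $U$ with $M$.

We choose the Casson handles and the metric together. We build compact
manifolds $X_0\subset X_1\subset\cdots$, each obtained from the previous one by
attaching a $1$-handle of $M$ or a kinky handle. The kinky handle is attached
along the attaching circle of a $2$-handle of $M$, or along a standard loop of
an earlier kinky handle, with the prescribed framing. Only finitely many loops
appear at each step. We can thus order the steps so that every handle of $M$
and every loop is eventually treated, and then $U=\bigcup\Int X_i$.

Suppose that $X_i$ has an ASDE pair, with Einstein metric $g_i$, and fix
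$o\in\Int X_0$. Since $g_i$ is complete, there is a compact set $A_i\subset\Int
X_i$ containing $A_{i-1}$ and the $g_i$-ball of radius $i$ about $o$. We also
make $A_i$ contain the $i$th term of a fixed exhaustion of $\Int X_l$, for each
$l\leq i$. The interiors of the $A_i$ then exhaust $U$.

Apply Theorem~\ref{handles} to $X_i$ and $A_i$. If the next handle is kinky,
its framing $n$ is prescribed, and we give it $k\geq1$ positive kinks, where
$n\leq n_0+k/2$. We obtain an ASDE pair on $X_{i+1}$. We take $g_{i+1}$ so
close to $g_i$ that
\[
\|g_{i+1}-g_i\|_{C^i(A_l,\,g_l)}\leq2^{-i-3}\qquad\text{for all }l\leq i .
\]
The $g_i$ converge smoothly on compact subsets of $U$ to an ASDE metric $g$,
and $g\geq\frac12g_i$ on $A_i$. A curve which starts at $o$ and leaves $A_i$
has $g$-length at least $i/2$. Hence $g$ is complete.
\end{proof}

\begin{example}
Take $X_0=B^4$. Superfluous $0$-handles can be cancelled, so the theorem
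applies to every connected oriented manifold with a proper Morse function,
bounded below, whose indices are at most two. This class is closed under
reversal of orientation. It contains all Stein surfaces, the interiors of all
plumbings, and the complement of a point in $\C P^2$, $S^2\times S^2$ or the K3
surface \cite{GS}.

Other choices of $X_0$ give manifolds with $H_3\neq0$. Let $Y$ be a hyperbolic
three-manifold obtained by even integral surgery on a knot. The hyperbolic
metric $dr^2+\cosh^2\!r\,g_Y$ gives an ASDE pair on $Y\times[0,1]$. Attaching
the dual $2$-handle on each side, we find that $S^2\times S^2$ with two points
removed is homeomorphic to a complete ASDE manifold.
\end{example}

Our last application uses a theorem of S. Eli, J. Hom and T. Lidman
\cite[Theorem~1.3]{EHL}, which builds on work of S. Gadgil \cite{Gad}. Let $Z$
be the complement in $B^4$ of a slice disc for the positive untwisted Whitehead
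double of a nontrivial slice knot. Attach a Casson handle along the $0$-framed
meridian and remove the boundary. Their theorem says that the result is an
exotic $\R^4$, provided that the Casson handle contains an infinite chain of
positive kinks.

\begin{theorem}\label{exotic}
There is a complete ASDE manifold which is homeomorphic but not diffeomorphic
to $\R^4$.
\end{theorem}

\begin{proof}
Let $H$ be the ball with two $1$-handles, drawn as two dotted circles with
meridians $x$ and $y$. Let $\gamma\subset\del H$ be a band sum of small copies
of $x$ and $y$ representing the word $(xy)x(xy)^{-1}y^{-1}$. Let $H_n$ be
obtained by attaching a $2$-handle along $\gamma$ with framing $n$. Let $\mu$
be another small meridian of the first dotted circle, with framing $0$.

A $2$-handle along $\mu$ cancels the first $1$-handle. The band can then be
retracted, so that $\gamma$ becomes a meridian of the second dotted circle and
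cancels it, whatever the value of $n$. Thus $H_n$ is the complement in $B^4$ of
a slice disc, namely the cocore of the handle along $\mu$, and $\mu$ is its
$0$-framed meridian. Let $K_n$ be the boundary of this disc. The group
$\pi_1(H_n)=\langle x,y\mid xyx=yxy\rangle$ is not cyclic. It is a quotient of
$\pi_1(\del H_n)$, because $H_n$ has no $3$-handles. Since $\del H_n$ is the
$0$-surgery on $K_n$, this knot is nontrivial.

Let $T$ be the kinky handle with one positive kink, and let $Z_n=H_n\cup_\mu
T$. Then $Z_n$ is the complement of a slice disc for the positive Whitehead
double of $K_n$, and the standard loop of $T$ is its $0$-framed meridian
\cite[\S2.2]{EHL}. Now attach the handles in the other order. The curve $\mu$
runs once over a $1$-handle, and $T\cong S^1\times B^3$, so $H\cup_\mu T$ is
again a ball with two $1$-handles. The manifold $Z_n$ is obtained from it by
attaching a $2$-handle along the fixed knot $\gamma$ with framing $n$. By
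Theorem~\ref{handles}, with $k=0$, it has an ASDE pair when $n$ is sufficiently
negative.

Apply Theorem~\ref{main} with $X_0=Z_n$ and a single $2$-handle, attached along
the meridian. Then $M=\R^4$. The Casson handle in $U$ has only positive kinks,
so $U$ is an exotic $\R^4$ by the theorem quoted above.
\end{proof}

\begin{remark}
The metrics of Theorem~\ref{main} are limits of conformally compact metrics,
but we make no claim about their own behaviour at infinity. Our construction
also gives no way to attach a $3$-handle. In particular, it does not decide
whether $S^3\times\R$, with any smooth structure, has a complete ASDE metric.
\end{remark}

\begin{thebibliography}{BCGP}

\bibitem[ALR]{ALR} B. Araneda, J. Lucietti and V. Rallabhandi, \emph{On toric
self-dual Einstein gravitational instantons}, arXiv:2606.21455.

\bibitem[Aro]{Aro} N. Aronszajn, \emph{A unique continuation theorem for
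solutions of elliptic partial differential equations or inequalities of second
order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem[Biq]{Biq} O. Biquard, \emph{M\'etriques autoduales sur la boule},
Invent. Math. \textbf{148} (2002), 545--607.

\bibitem[BCGP]{BCGP} C. P. Boyer, D. M. J. Calderbank, K. Galicki and
P. Piccinni, \emph{Toric self-dual Einstein metrics as quotients}, Comm. Math.
Phys. \textbf{253} (2005), 337--370.

\bibitem[CP]{CP} D. M. J. Calderbank and H. Pedersen, \emph{Selfdual Einstein
metrics with torus symmetry}, J. Differential Geom. \textbf{60} (2002),
485--521.

\bibitem[CS]{CS} D. M. J. Calderbank and M. A. Singer, \emph{Einstein metrics
and complex singularities}, Invent. Math. \textbf{156} (2004), 405--443.

\bibitem[CJD]{CJD} R. Capovilla, T. Jacobson and J. Dell, \emph{Gravitational
instantons as $SU(2)$ gauge fields}, Classical Quantum Gravity \textbf{7}
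(1990), L1--L3.

\bibitem[CL]{CL} S.-Y. A. Chang and H. Liu, \emph{Boundary value problems for
the $SU(\infty)$-Toda equation via the Onofri inequality}, arXiv:2609.37282.

\bibitem[EHL]{EHL} S. Eli, J. Hom and T. Lidman, \emph{Distinguishing exotic
$\R^4$'s with Heegaard Floer homology}, arXiv:2601.08767.

\bibitem[Fin]{Fin} J. Fine, \emph{A gauge theoretic approach to the
anti-self-dual Einstein equations}, arXiv:1111.5005.

\bibitem[FHKS]{FHKS} J. Fine, Y. Herfray, K. Krasnov and C. Scarinci,
\emph{Asymptotically hyperbolic connections}, Classical Quantum Gravity
\textbf{33} (2016), arXiv:1512.07109.

\bibitem[FLS]{FLS} J. Fine, J. D. Lotay and M. Singer, \emph{The space of
hyperk\"ahler metrics on a $4$-manifold with boundary}, Forum Math. Sigma
\textbf{5} (2017), e6.

\bibitem[Fre]{Fre} M. H. Freedman, \emph{The topology of four-dimensional
manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

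\bibitem[Gad]{Gad} S. Gadgil, \emph{Open manifolds, Ozsv\'ath--Szab\'o
invariants and exotic $\R^4$'s}, Expo. Math. \textbf{28} (2010), 254--261.

\bibitem[Gom]{Gom} R. E. Gompf, \emph{Handlebody construction of Stein
surfaces}, Ann. of Math. \textbf{148} (1998), 619--693.

\bibitem[GS]{GS} R. E. Gompf and A. I. Stipsicz, \emph{$4$-manifolds and Kirby
calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem[Hit]{Hit} N. J. Hitchin, \emph{Twistor spaces, Einstein metrics and
isomonodromic deformations}, J. Differential Geom. \textbf{42} (1995), 30--112.

\bibitem[Joy]{Joy} D. D. Joyce, \emph{Explicit construction of self-dual
$4$-manifolds}, Duke Math. J. \textbf{77} (1995), 519--552.

\bibitem[LeB]{LeB} C. LeBrun, \emph{On complete quaternionic-K\"ahler
manifolds}, Duke Math. J. \textbf{63} (1991), 723--743.

\bibitem[LL]{LL} M. Li and H. Liu, \emph{Poincar\'e--Einstein $4$-manifolds
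with conformally K\"ahler geometry}, arXiv:2510.04928.

\bibitem[MP]{MP} R. Mazzeo and F. Pacard, \emph{Maskit combinations of
Poincar\'e--Einstein metrics}, Adv. Math. \textbf{204} (2006), 379--412.

\bibitem[PP]{PP} D. N. Page and C. N. Pope, \emph{Inhomogeneous Einstein
metrics on complex line bundles}, Classical Quantum Gravity \textbf{4} (1987),
213--225.

\bibitem[Ped]{Ped} H. Pedersen, \emph{Einstein metrics, spinning top motions
and monopoles}, Math. Ann. \textbf{274} (1986), 35--59.

\bibitem[Tod]{Tod} K. P. Tod, \emph{A note on Riemannian anti-self-dual
Einstein metrics with symmetry}, arXiv:hep-th/0609071.

\end{thebibliography}
\end{document}
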